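\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\uk}{{\underline k}}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
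\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Levi conditions for systems]{Necessary and sufficient Levi conditions for first-order systems in two independent variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 35L45; Secondary: 35L80, 35A27}
\keywords{Weakly hyperbolic systems, variable multiplicities, Levi conditions, strong hyperbolicity, Dieudonn\'e determinant}

\begin{document}

\begin{abstract}
For $N\times N$ systems $\del_t+A(t,x)\del_x+B(t,x)$ with real analytic coefficients, a necessary and sufficient condition for $C^\infty$ well-posedness of the Cauchy problem is established. Nothing is assumed about $N$, the multiplicities of the characteristic roots, or the Jordan structure of $A$. The condition says that, at every scale, the Dieudonn\'e determinant of the system has the same degree as the characteristic polynomial. As a consequence, the strongly hyperbolic systems are characterized.
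\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{CP}
LU:=\del_tU+A(t,x)\del_xU+B(t,x)U=F(t,x),\qquad U(t_0,x)=U_0(x),
\end{equation}
where $A$, $B$ are complex $N\times N$ matrices, real analytic near the origin of $\R^2$. The problem is called \emph{well-posed} if the origin has a neighborhood $\mathcal O$ such that, for all small $|t_0|$ and all $F\in C^\infty(\R^2)$, $U_0\in C^\infty(\R)$, there is a solution in $C^\infty(\mathcal O\cap\{t\geq t_0\})$. Uniqueness near the origin is guaranteed by Holmgren's theorem. Our aim is to determine all $A$ and $B$ for which \eqref{CP} is well-posed.

By the Lax--Mizohata theorem, the eigenvalues $\lambda_1,\dots,\lambda_N$ of $A$ have to be real. Where they are multiple, further conditions are needed, whose study goes back to \textsc{Levi} \cite{Levi} and \textsc{A.~Lax} \cite{Lax}. For systems with constant multiplicities these conditions are known, see \textsc{Kajitani} \cite{Kaj}, \textsc{Matsumoto} \cite{Mat}, \textsc{D'Agnolo--Taglialatela} \cite{DT}, \textsc{Taglialatela--Vaillant} \cite{TV}. For variable multiplicities, \textsc{Nishitani} gave the complete answer for second-order equations \cite{N84} and for $N=2$ \cite{N98,N14}. For larger $N$, there are necessary conditions in the spirit of \textsc{Ivrii--Petkov} \cite{IP}, due to \textsc{Bove--Nishitani} \cite{BN}. There are also sufficient conditions for special classes. \textsc{Dreher--Witt} \cite{DW} treat, in any dimension, symmetrizable principal parts degenerating like a power of $t$. Principal parts depending on $t$ only or on $x$ only are treated by \textsc{Colombini--Orr\`u} \cite{CO}, \textsc{Garetto--Ruzhansky} \cite{GR}, and \textsc{Spagnolo--Taglialatela} \cite{ST}, among others.

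A classical example suggests what the general condition should be. Elimination of the second unknown from the system with
\[
A=\begin{pmatrix}0&1\\ t^{2l}&0\end{pmatrix},\qquad B=\begin{pmatrix}0&0\\ t^k&0\end{pmatrix}
\]
produces the operator $\del_t^2-t^{2l}\del_x^2-t^k\del_x$. Its Cauchy problem is well-posed exactly if $k\geq l-1$, and this is the Levi condition on which the class of \cite{DW} is modeled. Give $t$, $\del_t$, $\del_x$ the degrees $-1$, $\gamma$, $\delta$. Then $k\geq l-1$ means that, for all $\gamma\geq1$ and $\delta>0$, the result of the elimination has the same degree as the characteristic polynomial
\[
p(t,x,\tau,\xi)=\det\bigl(\tau+A(t,x)\xi\bigr).
\]

In general, this comparison has to be made along curves. A \emph{scale} is a pair $(\psi,\beta)$, where $\psi$ is a real convergent Puiseux series in $t\geq0$ with $\psi(0)=0$, and $\beta>0$ is rational. Substitute
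\[
x=\psi(t)+t^\beta w .
\]
For a suitable $q\in\N$ and all but finitely many $w_0\in\C$, the eigenvalues become holomorphic functions of $(t^{1/q},w)$ near $(0,w_0)$. For a meromorphic germ $a$ at this point, let $\val a\in\mathbb Q\cup\{\infty\}$ be its order in $t$. Fix an index $j$, put $L_j=\del_t+\lambda_j\del_x$, and choose \emph{weights}
\begin{equation}\label{weights}
\gamma\geq\gamma_j:=\max\{1,\,\beta-\val(\lambda_j-\psi')\},\qquad \delta\geq\beta .
\end{equation}
The degree of a scalar differential operator is defined by
\begin{equation}\label{deg}
\deg\sum_{i,k}a_{ik}L_j^i\del_x^k=\max_{i,k}\,(i\gamma+k\delta-\val a_{ik}).
\end{equation}
It extends to the skew field of fractions. Over this skew field, a square matrix $M$ can be made triangular by adding left multiples of rows to other rows. The sum of the degrees of the resulting diagonal entries depends only on $M$. It is the degree of the Dieudonn\'e determinant $\Det M$, see \cite{Die}.

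\begin{definition}
The system $L$ satisfies the \emph{Levi condition} if
\begin{equation}\label{Levi}
\deg\Det L=\sum_{i=1}^N\max\{\gamma,\ \delta-\val(\lambda_i-\lambda_j)\}
\end{equation}
for all scales, all $j$, and all weights \eqref{weights}, and if the same holds after the reflection $t\mapsto-t$.
\end{definition}

The right-hand side of \eqref{Levi} is the degree of $p$. We shall prove:

\begin{theorem}\label{main}
\textup{(a)} The Cauchy problem \eqref{CP} is well-posed if and only if the eigenvalues of $A$ are real near the origin and $L$ satisfies the Levi condition.

\textup{(b)} For each sign of $t$, it is enough to require \eqref{Levi} for the curves $\psi$ in a finite set $\Psi$ determined by $p$, see \eqref{Psi}.

\textup{(c)} A well-posed problem is solvable in both time directions, with a finite loss of regularity: on a neighborhood $\mathcal O$ of the origin,
\[
\|U\|_{C^k(\mathcal O)}\leq C_k\bigl(\|U_0\|_{C^{k+k_0}}+\|F\|_{C^{k+k_0}}\bigr),\qquad k\in\N,
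\]
where $k_0$ is independent of $k$ and $t_0$.
\end{theorem}

This also settles which systems are well-posed for all lower-order terms. Let $E_{ab}$ denote the constant matrix units.

\begin{theorem}\label{strong}
The following statements are equivalent\/\textup{:}

\textup{(a)} The Cauchy problem for $L+B'$ is well-posed for every analytic matrix $B'$.

\textup{(b)} It is well-posed for $L$ and for the $N^2$ systems $L+E_{ab}$.

\textup{(c)} The eigenvalues of $A$ are real, $L$ satisfies the Levi condition, and all entries of $L^{-1}$ have degree $\leq0$ for each of the degrees occurring in that condition.
\end{theorem}

\begin{remark}
(a) One Gaussian elimination, independent of the scale, writes $\Det L$ as a product of scalar differential operators and their inverses. Thus \eqref{Levi} compares Newton polyhedra along finitely many curves.

(b) We do not determine the least possible $k_0$. For the class studied there, \cite{DW} gives an explicit bound on the loss.
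\end{remark}

Section~\ref{S2} shows that $\deg\Det$ is convex in the weights. This lets us pass from the Levi condition to bounds on principal symbols, with no normal form of $L$ and no trace of the apparent singularities that elimination creates. In Section~\ref{S3}, the roots are arranged in clusters. For each cluster we derive a closed system of differential inequalities; the key is an application of the Artin--Rees lemma. Theorem~\ref{main} is proved in Section~\ref{S4}, where these inequalities are integrated along complex characteristics. Theorem~\ref{strong} and a family of examples are found in Section~\ref{S5}, and two auxiliary proofs in the appendices.

Several ingredients have a history. Noncommutative determinants enter Levi conditions in \cite{BN,DT,Mat}. The convexity just mentioned is a relative of the regularity theorem of \textsc{Sato--Kashiwara} \cite{SK} and of the single polytope theorem of \textsc{Kielak} \cite{Kie}. Testing along the real parts of the zeros of the discriminant is \textsc{Nishitani}'s idea \cite{N84,N98}. Products of first-order factors serve as unknowns in \cite{Lax,Levi} and in \textsc{Peyser} \cite{Pey}. Thin complex domains are used by \textsc{Bony--Schapira} \cite{BS}, and our projectors are those of adiabatic theory, see \textsc{Sj\"ostrand} \cite{Sj}. The proof of necessity is a variant of the dilation method of \cite{IP}.

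\section{Degrees and determinants}\label{S2}

\subsection{The characteristic roots}

Until Section~\ref{nec}, the eigenvalues are assumed to be real at real points. At such points we may order them, $\lambda_1\leq\dots\leq\lambda_N$. They are then Lipschitz continuous, as are the ordered roots of any monic hyperbolic polynomial with smooth coefficients, by \textsc{Bronshtein}'s theorem \cite{Br}. Let $\phi_j(t)$, $t\geq0$, be the solution of $\phi_j'=\lambda_j(t,\phi_j)$, $\phi_j(0)=0$.

Let $\Delta(t,x)\not\equiv0$ be the discriminant of the square-free part of $p(t,x,\tau,1)$. By the theorems of Weierstrass and Puiseux, $\Delta$ is a unit times $t^n\prod_\nu(x-\chi_\nu(t))$, with convergent complex Puiseux series $\chi_\nu$. The exceptional values of $w_0$ for a scale are the finite limits of $(\chi_\nu-\psi)/t^\beta$. Analytic continuation in $w$ permutes the eigenvalues and preserves $\val$, so the Levi condition does not depend on $w_0$. Put
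\begin{equation}\label{Psi}
\Psi=\{\phi_1,\dots,\phi_N\}\cup\{\Re\chi_\nu\},\qquad d(t,x)=\min_{\psi\in\Psi}|x-\psi(t)| .
\end{equation}
A point $(t,x)$ near the origin, with $t>0$ and $x\in\C$, is called \emph{regular} if $d>0$ and $|x-\chi_\nu(t)|\geq|\Im x|/2$ for all $\nu$. At such a point, $|x-\chi_\nu(t)|\geq d/3$.

\begin{lemma}\label{roots}
\textup{(a)} For real $t$ and complex $x$, the eigenvalues can be numbered so that $|\lambda_j(t,x)-\lambda_j(t,\Re x)|\leq C|\Im x|$. At regular points, $|\del_x^i\lambda_j|\leq C_id^{1-i}$ for $i\geq1$.

\textup{(b)} The $\phi_j$ are convergent Puiseux series.
\end{lemma}

The proof is given in Appendix~\ref{A1}.

\subsection{Convexity}

Fix a scale and an index $j$. Let $\cD$ be the ring of differential operators whose coefficients are meromorphic germs in $(t^{1/q},w)$. It is a Noetherian domain, so it has a skew field of fractions.

The derivations $\del_x$ and $L_j$ lower $\val$ by at most $\beta$ and $\gamma_j$, respectively. Moreover, $[\del_x,L_j]=(\del_x\lambda_j)\del_x$ and $\val\del_x\lambda_j\geq0$. Hence, if the inequalities \eqref{weights} are strict, commutators have lower degree than products, and the parts of top degree multiply like commutative polynomials. This has three consequences, which extend to all weights by continuity:
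\begin{itemize}
\item $\deg QQ'=\deg Q+\deg Q'$. Thus $\|Q\|:=e^{\deg Q}$ is a multiplicative ultrametric norm on the skew field.
\item In \eqref{deg}, $L_j$ may be replaced by $X=L_j+a\del_x$, provided that $\delta-\val a\leq\gamma$.
\item An operator and its transpose have the same degree. So $L$ and the transposed system $L^{\mathrm t}$ satisfy \eqref{Levi} simultaneously.
\end{itemize}
The degree of a matrix is the largest degree of an entry.

Let $M$ be a square matrix over $\cD$ that is invertible over the skew field. The map $v\mapsto vM$ on row vectors is linear over the coefficient field. Restrict it to vectors of order at most $n$, and write down its matrix in the basis of monomials $X^i\del_x^k$ times unit vectors. Let $V_n(M)$ be the maximum, over all maximal minors $\mathfrak m$ of this matrix, of
\[
\sum\deg(\text{column labels of }\mathfrak m)-\sum\deg(\text{row labels of }\mathfrak m)-\val\mathfrak m .
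\]

\begin{lemma}\label{volume}
We have $\deg\Det M=\lim_{n\to\infty}2n^{-2}V_n(M)$. In particular, $\deg\Det M$ is a convex function of $(\gamma,\delta)$.
\end{lemma}

The formula is proved in Appendix~\ref{A2}. Convexity follows because $V_n(M)$, for $X=L_j$, is a maximum of affine functions.

The usual order $\ord Q$ and principal symbol $\sigma(Q)$ extend to the skew field. The degree of a polynomial symbol is defined as in \eqref{deg}, by expanding it in powers of $\tau+\lambda_j\xi$ and $\xi$, and it extends to rational symbols. Write $\deg_r$ for the degree on the \emph{ray} of weights $(\gamma+r,\delta+r)$, $r\geq0$. Then
\begin{equation}\label{asympt}
\deg_rQ=\deg\sigma(Q)+r\ord Q\qquad\text{for large }r .
\end{equation}
Since $\sigma(L)$ is invertible, Gaussian elimination gives $\deg_r\Det L=\deg p+Nr$ for large $r$. The \emph{excess}
\begin{equation}\label{excess}
\fe(\gamma,\delta)=\deg\Det L-\deg p
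\end{equation}
is therefore convex and eventually zero along each ray. In particular, $\fe\geq0$. Condition \eqref{Levi} says that $\fe=0$.

\begin{lemma}\label{symbol}
Assume \eqref{Levi} for the given scale. Let $Q\neq0$ be an entry of $Q_1L^{-1}+Q_2$, where $Q_1$, $Q_2$ are matrices over $\cD$. Then $\deg_rQ$ is convex in $r$, and $\|\sigma(Q)\|\leq\|Q\|$.
\end{lemma}

\begin{proof}
Write $Q=aL^{-1}b+c$ with a row $a$, a column $b$, and a scalar $c$ over $\cD$. Then
\[
\deg_rQ=\deg_r\Det\begin{pmatrix}L&b\\-a&c\end{pmatrix}-\deg_r\Det L .
\]
The first term is convex by Lemma~\ref{volume}, and the second is affine by \eqref{Levi}. A convex function lies above its asymptote \eqref{asympt}.
\end{proof}

\subsection{The formal parametrix}

Let $R=\sum_{n\geq0}R_n$ be the two-sided inverse of $L$ for the Leibniz product $\circ$ of formal symbols in $(t,x,\tau,\xi)$. Here $R_n$ is homogeneous of degree $-1-n$. The recursion
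\[
R_0=\sigma(L)^{-1},\qquad R_n=-R_0(\del_t+A\del_x+B)R_{n-1}
\]
shows that $p^{2n+1}R_n$ is a polynomial with holomorphic coefficients. In the same way, $(Q\circ R)_n$ denotes the component lying $n$ orders below $\ord Q-1$.

\begin{lemma}\label{poles}
Let $Q$ be a product of scalar differential operators, $K$ of which have principal symbols divisible by a factor $p'$ of $p$. Then $(p/p')^{2n+1}(Q\circ R)_n$ is a polynomial for $4n<K$.
\end{lemma}

\begin{proof}
In each term of $(Q\circ R)_n$, all but at most $2n$ of the factors contribute their undifferentiated principal symbols. The denominator divides $p^{2n+1}$.
\end{proof}

\section{Clusters of characteristic roots}\label{S3}

In this section, \eqref{Levi} is assumed for all scales $(\psi,\beta)$ with $\psi\in\Psi$.

\subsection{Clusters and charts}

The set $\{1,\dots,N\}$ is the \emph{top cluster}. Given a cluster $G$, let $b=b_G\in[1,\infty]$ be the least vanishing order of $\phi_i-\phi_j$ for $i,j\in G$. If $b<\infty$, the classes of the relation $\phi_i-\phi_j=o(t^b)$ in $G$ are again clusters, the \emph{children} of $G$. The parent of $G$ is denoted by $G^*$, and $b^*=b_{G^*}<b$. We agree that $t^\infty=0$.

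For each cluster, choose one curve $\phi=\phi_G$ among the $\phi_j$, $j\in G$, and set
\[
m=|G|,\qquad z=x-\phi(t),\qquad D=\del_t+\phi'\del_x,\qquad s=t^{b^*-1},\qquad \rho=\frac{td}{|z|}.
\]
For the top cluster, $s=1$. By Lemma~\ref{roots}, $\lambda_i-\phi_i'=O(|x-\phi_i|)$, also for complex $x$. Hence
\begin{equation}\label{speeds}
\begin{aligned}
&|\lambda_j-\phi'|\leq C(t^{b-1}+|z|)&&\text{for }j\in G,\\
&\lambda_i-\phi'=(\phi_i-\phi)'\,(1+O(t))&&\text{for }i\notin G,\ z=O(t^{b^*}).
\end{aligned}
\end{equation}
For $z=O(t^{b^*})$, the roots of $G$ are thus those with $\lambda_j-\phi'=o(s)$, while the others satisfy $|\lambda_i-\phi'|\geq2cs$ with some $c>0$. Let $P_G$ be the operator with symbol $\prod_{j\in G}(\tau+(\lambda_j-\phi')\xi)$ in the coordinates $(t,z)$.

Given a large constant $\Lambda$, let $\Omega_G$ be the set of regular points with
\[
\Lambda t^b\leq|z|\leq3\Lambda t^{b^*}.
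\]
For the top cluster, the upper bound is dropped.

We cover $\Omega_G$ by charts. Fix $\psi\in\Psi$, put $\tilde d=x-\psi(t)$, and consider the points of $\Omega_G$ at which $d=|\tilde d|$. Let $0=\beta_0<\beta_1<\dots<\beta_n=\infty$ be a list containing $b$, $b^*$, and the vanishing orders of $\psi-\phi$ and all $\psi-\chi_\nu$. Every sequence of such points tending to the origin has a subsequence of one of two kinds, and we attach coordinates to each kind:
\begin{itemize}
\item[(i)] $\tilde d/t^{\beta_i}\to w_0\neq0$. Put $w_1=t^{1/q}$, $w_2=\tilde d/t^{\beta_i}-w_0$, and $f=w_1$.
\item[(ii)] $t^{\beta_{i+1}}\ll d\ll t^{\beta_i}$. Put $w_1=(\tilde d/t^{\beta_i})^{1/q}$, $w_2=t^{(\beta_{i+1}-\beta_i)/q}/w_1$, and $f=w_1w_2$. If $\beta_{i+1}=\infty$, take $w_2=t^{1/q}$ instead.
\end{itemize}
Here $q$ is sufficiently divisible. Whatever polydiscs about $w_1=w_2=0$ are chosen in these charts, finitely many of them cover $\Omega_G$ near the origin, by compactness.

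Fix a chart, and let $S=\C\{w_1,w_2\}$, $S_f=S[1/f]$. The units of $S_f$ will be called \emph{monomials}. If the difference of two monomials is a monomial or zero, then one of them divides the other over $S$. The \emph{scales of the chart} are $(\psi,\beta_i)$ in case (i), and all $(\psi,\beta)$ with $\beta_i<\beta<\beta_{i+1}$ and $w_0=1$ in case (ii). Laurent expansion shows that
\begin{equation}\label{normal}
S=\{a\in S_f\colon \val a\geq0\text{ at all scales of the chart}\}.
\end{equation}

Since $|z|\geq d$ and $|x-\chi_\nu|\geq d/3$ along our sequence, no cancellation occurs in $z=\tilde d+(\psi-\phi)$ or in $x-\chi_\nu=\tilde d+(\psi-\chi_\nu)$. Each of these functions is a unit of $S$ times its larger summand. Hence $\Delta$ is a monomial. After increasing $q$, the eigenvalues are single-valued off $f=0$ and bounded. So they belong to $S$, and their nonzero differences are monomials.

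Put $\tilde\rho=t\tilde d/z$ and, for $j\in G$ and $i\notin G$,
\[
X_j=\tilde\rho L_j,\quad Z=\tilde d\,\del_x,\quad\Theta=\frac{\tilde d}{s}D,\qquad
\mu_j=\frac{t(\lambda_j-\phi')}{z},\quad\ve=\frac{z}{t^{b^*}},\quad c_i=\frac{s}{\lambda_i-\phi'} .
\]
For the top cluster, set $\ve=0$ and $\Theta=0$ instead. By \eqref{speeds} and \eqref{normal}, we have $\mu_j,\ve,c_i\in S$, and $\ve\mu_j$ vanishes at the center of the chart. Moreover,
\begin{equation}\label{fields}
X_j=\tilde\rho D+\mu_jZ,\qquad\ve X_j=\Theta+\ve\mu_jZ,
\end{equation}
and $Z+c_i\Theta$ is a monomial times $L_i$. The functions $\tilde\rho D\log t=\tilde d/z$ and $\tilde\rho D\log\tilde d=t(\phi-\psi)'/z$ belong to $S$. Consequently $X_j$, $Z$, $\Theta$ map $S$ into $S$, and each monomial $g$ into $gS$.

\subsection{The operator classes \boldmath$\cF_{\bk,l}$}

Take a scale of the chart, an index $j\in G$, and numbers $\tau_*,\xi_*\geq1$. Determine $\gamma$, $\delta$ by $\|X_j\|=\tau_*$, $\|Z\|=\xi_*$. These weights satisfy \eqref{weights}, because $X_j\log t$ and $X_j\log\tilde d$ belong to $S$. The norms so obtained are the \emph{norms of the chart}. Note that $\|X_i\|=\max\{\tau_*,\|\mu_i-\mu_j\|\xi_*\}$.

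Let $J\subset G$ index the distinct roots of $G$. For $\bk\in\N^J$ and $l\in\N$, put
\[
W_{\bk,l}=\max\{\xi_*,\|\ve\|\tau_*\}^l\prod_{i\in J}\|X_i\|^{k_i}.
\]
Let $\cF_{\bk,l}$ consist of all $Q\in\cD_f:=S_f[\del_t,\del_x]$ such that $\|Q\|\leq W_{\bk,l}$ for all norms of the chart. Clearly $\cF_{\bk,l}\cF_{\bk',l'}\subset\cF_{\bk+\bk',l+l'}$, and $g\cF_{\bk,l}=\cF_{\bk,l}\,g$ for monomials $g$.

A \emph{word of type} $(\bk,l)$ is a product of at most $k_j$ letters $X_j$ for each $j\in J$, and at most $l$ letters from $\{Z,\Theta\}$. Such words belong to $\cF_{\bk,l}$. So do the operators
\[
Y_{\alpha,\bk}=\tilde d^{|\alpha|}\tilde\rho^{|\bk|}\nabla^\alpha L^\bk,\quad|\alpha|\leq l,\qquad\text{where}\quad\nabla^\alpha=s^{-\alpha_2}\del_x^{\alpha_1}D^{\alpha_2},\quad L^\bk=\prod_{j\in J}L_j^{k_j}.
\]
The factors of $L^\bk$ are taken in any fixed order. For the top cluster, only $\alpha_2=0$ is admitted in $Y_{\alpha,\bk}$.

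\begin{lemma}\label{words}
Let $g$ be a homogeneous polynomial symbol over $S_f$ with $\|g\|\leq W_{\bk,l}$ for all norms of the chart. Then $g$ is an $S$-linear combination of principal symbols of words of type $(\bk,l)$.

Consequently, every $Q\in\cF_{\bk,l}$ is a left $S$-linear combination of such words of length at most $\ord Q$. Their letters may be put in any prescribed order, or the words may be replaced by the corresponding operators $Y_{\alpha,\bk'}$.
\end{lemma}

\begin{proof}
Write $g=\sum_{i=0}^ng_i\,\sigma(X_j)^{n-i}\sigma(Z)^i$, and use induction on $|\bk|$.

Let $\bk=0$. Letting $\tau_*=\xi_*\to\infty$ gives $n\leq l$ unless $g=0$. Taking $\xi_*=1$ and $\tau_*\to\|\ve\|^{-1}$ gives $g_i\in\ve^{n-i}S$, by \eqref{normal}. Now use \eqref{fields}.

Let $k_j>0$. List the element $1$ with multiplicity $l$ and each $\mu_i-\mu_j$, $i\in J\setminus\{j\}$, with multiplicity $k_i$. These monomials can be arranged as $a_1,a_2,\dots$ so that each divides the next. For $\tau_*=1$, we have
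\[
\|g_n\|\,\xi_*^n\leq\prod_\nu\max\{1,\|a_\nu\|\xi_*\}.
\]
If the list has fewer than $n$ members, then $g_n=0$. Otherwise, the choice $\xi_*=\|a_n\|^{-1}$ (with $a_0=1$) gives $g_n\in a_1\cdots a_nS$. Modulo $\sigma(X_j)$, the symbol $a_1\cdots a_n\,\sigma(Z)^n$ is that of a word of type $(\bk,l)$. After subtracting a multiple of the symbol of this word, we have $g=\sigma(X_j)g'$. The norms being multiplicative, $g'$ satisfies the hypothesis with $k_j$ lowered by one.

The second assertion follows by induction on $\ord Q$.
\end{proof}

Write $\uk=(k,\dots,k)\in\N^J$, and let $\bk<\uk$ mean $\bk\leq\uk$, $\bk\neq\uk$. Put
\[
X=\prod_{j\in J}X_j,\qquad M=Z\prod_{i\notin G}(Z+c_i\Theta),\qquad m'=\ord M .
\]
On solutions of the system, a long word can be expressed by shorter ones:

\begin{proposition}\label{relation}
For all large $k$, we have $(MX)^k\mathbf 1=Q'+Q''L$, where $Q''$ is a matrix over $\cD_f$ and $Q'$ has entries in $\cF_{\uk,km'-1}+\sum_{\bk<\uk}\cF_{\bk,km'}$.
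\end{proposition}

\begin{proof}
Let $Q=(MX)^k$, and let $W[i]$, $\cF[i]$ denote the weight and the class with indices $(\uk+\underline i,km'+i)$. There is an $n_0$ such that
\[
\|f^{n_0}L^{\pm1}\|\leq(W_{\underline1,1})^{n_0}
\]
for all norms of the chart. Indeed, such a bound holds for every matrix over $\cD_f$. Further, $L^{-1}=Q_0^{-1}Q_1$ with a matrix $Q_1$ and a scalar $Q_0\neq0$ over $\cD_f$. The norm $\|Q_0\|$ is bounded below by a fixed power of $\|f\|$, as the highest power of $\tau$ in $\sigma(Q_0)$ shows.

We first find a relation with a loss independent of $k$. Let $n\in\N$. For large $k$, Lemma~\ref{poles} with $p'=p$ shows that $QL^{-1}$ is a matrix over $\cD_f$ up to terms of order less than $\ord Q-n$. The entries of $f^{n_0}QL^{-1}$ have norm at most $W[n_0]$. If such an entry has order at least $\ord Q-n$, its principal symbol is a polynomial over $S_f$. This symbol obeys the same bound by Lemma~\ref{symbol}, so it is the symbol of an element of $\cF[n_0]$ by Lemma~\ref{words}. Subtract this element and repeat, until the order is less than $\ord Q-n$. Then multiply by $f^{n_0}$ on the left and by $L$ on the right. We obtain
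\begin{equation}\label{approx}
f^{2n_0}Q\,\mathbf 1=Q_2+Q_3L,\qquad Q_2\text{ over }\cF[2n_0],\quad\ord Q_2\leq\ord Q-n,
\end{equation}
with a matrix $Q_3$ over $\cD_f$.

Now we remove the loss. With central variables $y_0$ and $y=(y_j)_{j\in J}$, form the ring
\[
\cG=\bigoplus_{\bk,l}\cF_{\bk,l}\,y^\bk y_0^l .
\]
By Lemma~\ref{words}, it is generated over $S[y_0,y]$ by the elements $X_jy_j$, $Zy_0$, $\Theta y_0$, and the commutator of two generators is a linear combination of the generators and $1$. Filtering by the number of generators gives a commutative Noetherian graded ring. So $\cG$ is left Noetherian.

Let $\cM$ be the image of $\cG^N$ in $(\cD_f^N/\cD_f^NL)[y_0,y]$. Let $I\subset\cG$ be the ideal generated by $y_0$ and the $y_j$, and let $g=(fy_0\prod_jy_j)^{2n_0}$. Then $g$ acts injectively on $\cM$, and $g\cM$ is a submodule because $\cG g=g\cG$. The Artin--Rees lemma holds, with its usual proof, for finitely generated modules over a left Noetherian ring and ideals generated by central elements, see \cite[\S4.2]{MR}. Hence there is an $n$ with
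\[
I^n\cM\cap g\cM\subset Ig\cM=gI\cM .
\]
Take \eqref{approx} for this $n$, and let $v\in\cM$ be a row of $Q\,y^{\uk}y_0^{km'}\mathbf 1$. By Lemma~\ref{words}, the words occurring in $Q_2$ fall short of the full length by at least $n$ letters. Thus $gv\in I^n\cM$. It follows that $v\in I\cM$, which is the assertion.
\end{proof}

\subsection{Differential inequalities}

The factor $M$ involves the roots outside $G$. It can be removed when $P_G^Kv$ is small. For a holomorphic $\C^N$-valued germ $v$ at a point of $\Omega_G$, a number $0<h\leq\min\{t,d\}$, and integers $k,K,l,l'$, define
\begin{align*}
[v]&=\max_{|\alpha|\leq l'}h^{|\alpha|}|\nabla^\alpha v|,\qquad
E=\max_{\bk<\uk}\rho^{|\bk|}\bigl|(h\del_x)^lL^\bk v\bigr|,\\
E_i&=\max_{|\alpha|=i,\ \bk\leq\uk}\rho^{|\bk|}h^i\bigl|\nabla^\alpha L^\bk v\bigr|,\\
E'&=\frac hd\sum_{i<l}E_i+h^{-kN}\bigl[(h/s)^{mK}P_G^Kv\bigr]+h^{-l'}[Lv].
\end{align*}
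For the top cluster, $\alpha_2=0$ in $E_i$, and the term with $P_G$ is omitted.

\begin{proposition}\label{pointwise}
There are $k$, $C$, and a neighborhood of the origin with the following property. For each $K\geq2$ there are $l$, $l'$, $C_K$ such that, at all points of $\Omega_G$ in this neighborhood,
\begin{align}
&E_i\leq C_Kh^{-kN}[v]\quad\text{for }i\leq l,\label{pa}\\
&E_l\leq C_K(E+E'),\label{pb}\\
&\rho^{|\bk|+1}\bigl|L_j(h\del_x)^lL^\bk v\bigr|\leq(C+C_K\rho)E+C_KE'\quad\text{for }\bk\leq\uk,\ k_j<k.\label{pc}
\end{align}
\end{proposition}

It will be essential that $k$ and $C$ do not depend on $K$.

\begin{proof}
Choose $k$ so that Proposition~\ref{relation} holds in each of finitely many charts covering $\Omega_G$ near the origin. Take $l\geq km'+mK$ and $l'$ large, and work in one chart.

Let $Q\in\cF_{\uk,i}$, $i\leq l$. Expand $Q$ in words with the letters $X_j$ on the left. Each $X_j$ is an $S$-linear combination of $\del_x$ and $s^{-1}D$. So $Q$ is an $S$-linear combination of operators $\tilde d^{\,i'}\nabla^\alpha$ with $i'\leq i$ and $|\alpha|\leq i'+kN$. Since $h\leq d$,
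\begin{equation}\label{crude}
(h/d)^i|Qv|\leq C_Qh^{-kN}[v].
\end{equation}
This proves \eqref{pa}.

Next, $\bigoplus_i\cF_{\uk,i}/\cF_{\uk,i-1}$ is a graded module over the commutative polynomial ring $S[Z,\Theta]$. It is generated by the $Y_\bk:=Y_{0,\bk}$, $\bk\leq\uk$, and the class of $Y_{\alpha,\bk}$ is $Z^{\alpha_1}\Theta^{\alpha_2}Y_\bk$. If $k_j<k$, then $\ve X_jY_\bk\in\cF_{\uk,0}$. By \eqref{fields}, every form $a(Z,\Theta)$ of degree $i$ therefore satisfies
\begin{equation}\label{eval}
a\,Y_\bk=a(1,-\ve\mu_j)\,Z^iY_\bk\qquad\text{if }k_j<k .
\end{equation}
By Proposition~\ref{relation}, the class of $Q''L$ is thus
\begin{equation}\label{class}
M^kY_\uk\mathbf 1-\sum_{\bk<\uk}C_\bk Z^{km'}Y_\bk,
\end{equation}
with matrices $C_\bk$ over $S$.

Let $\tilde p=\prod_{j\in G}(\Theta+\ve\mu_jZ)$. We claim that $\tilde p^KY_\uk$ is the class of $Y_\uk\,(\tilde d/s)^{mK}P_G^K$. Indeed, $(\tilde d/s)^{mK}P_G^K$ equals $\prod_{j\in G}(\ve X_j)^K$ modulo $\cF_{0,mK-1}$. When a letter $X_j$ is commuted with one of these factors, either a letter from $\{Z,\Theta\}$ or the letter $X_j$ is lost. In the second case, one of the remaining factors $\ve X_j$ can be counted as a letter $X_j$. So all commutators vanish in the graded module.

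At the center of the chart, $\tilde p=\Theta^m$, while $M(1,0)=1$. The resultant of $M$ and $\tilde p$ is therefore a unit, and each form of degree $l$ can be written as $aM^k+a'\tilde p^K$. (For the top cluster, $M=Z$ and we take $a'=0$.) Together with \eqref{eval} and \eqref{class}, this shows that for $|\alpha|=l$ and $\bk\leq\uk$, the operator $Y_{\alpha,\bk}\mathbf 1$ is a combination of the $Y_{(l,0),\bk'}$, $\bk'<\uk$, with coefficient matrices over $S$, up to terms from
\[
\cF_{\uk,l-1},\qquad \tilde d^{\,mK}\cF_{\uk,l-mK}\,s^{-mK}P_G^K,\qquad\cD_fL .
\]
Applied to $v$ and multiplied by $(h/d)^l$, these terms are bounded by the three parts of $C_KE'$; for the second one, use \eqref{crude}. This proves \eqref{pb}.

For the form $Z^l$, we have $a(1,-\ve\mu_j)=M(1,-\ve\mu_j)^{-k}$. Hence the coefficient matrices obtained for $\alpha=(l,0)$ do not depend on $K$ and $l$. If $k_j<k$, then $\tilde\rho^{|\bk|+1}L_jL^\bk$ is a fixed element of $\cF_{\uk,0}$. Therefore
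\[
\rho^{|\bk|+1}\bigl|(h\del_x)^lL_jL^\bk v\bigr|\leq CE+C_KE'.
\]
By Lemma~\ref{roots}~(a), the commutator $[L_j,(h\del_x)^l]$ contributes at most $C_K\rho(E+E')$. This gives \eqref{pc}.

Finally, all coefficients arise from finitely many germs by algebraic operations and differentiation, and we divide only by powers of finitely many monomials independent of $K$. So the coefficients in $S$ are bounded on a polydisc that does not depend on $K$.
\end{proof}

\subsection{Projectors}

Let $G$ be a cluster other than the top one, and $|z|\leq5\Lambda t^{b^*}$. For a formal symbol with rational components, let $\Res_G$ denote the sum of its residues in $\tau$ at the roots of $G$. The result is a formal series in powers of $\del_x$. Passing from $(t,x)$ to $(t,z)$ translates $\tau$ and adds $\tau$-derivatives to a symbol, so it does not change $\Res_G$. Define
\[
\Pi_G=\Res_GR .
\]
For the top cluster, the sum of all residues is $\Pi_G=\mathbf 1$. Clearly $\Pi_{G^*}$ is the sum of the $\Pi_G$ over the children $G$ of $G^*$.

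\begin{proposition}\label{proj}
\textup{(a)} For each differential operator $Q$, we have $Q\circ\Pi_G=\Res_G(Q\circ R)$ modulo left multiples of $L$, and
\[
\Res_G(Q\circ R)\circ\Pi_{G^*}=\Res_G(Q\circ R).
\]
In particular, $L\circ\Pi_G$ is a left multiple of $L$.

\textup{(b)} There is an $n_1$ such that, for all $K\geq0$, all $\alpha$, and $Q=\nabla^\alpha s^{-mK}P_G^K$,
\[
\Res_G(Q\circ R)=\sum_{n\geq K/4}a_n(t,x)\,\del_x^{\ord Q-n},\qquad|a_n|\leq C_{Q,n}\,t^{-n_1-nb^*}.
\]
This holds for $|z|\leq4\Lambda t^{b^*}$ and $t$ in an interval independent of $Q$ and $n$.
\end{proposition}

\begin{proof}
(a) Let $\Sigma=Q\circ R$. Since $\Sigma\circ L$ is a polynomial and $\tau$-derivatives have no residues, $\Res_G(\tau\Sigma)=-\Res_G\Sigma\circ(A\del_x+B)$. Hence
\[
\del_t\circ\Res_G\Sigma=\Res_G(\del_t\circ\Sigma)+\Res_G\Sigma\circ L .
\]
Composition with operators in $x$, on either side, commutes with $\Res_G$. The first claim follows by induction on $\ord Q$.

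Let $R'$ be the sum of the polar parts of $R$ at the roots of $G^*$. Then $L\circ R'=\mathbf 1-L\circ(R-R')$ has no poles at all, and it tends to $\Pi_{G^*}$ as $\tau\to\infty$. So $L\circ R'=\Pi_{G^*}$ and $R'=R\circ\Pi_{G^*}$. As $R-R'$ has no poles at the roots of $G$, the second claim follows.

(b) Use the coordinates $(t,z)$, the scale $(\phi,b^*)$, an index $j\in G$, and the weights $\gamma=1$, $\delta=b^*$. By \eqref{speeds}, these weights satisfy \eqref{weights}, and degrees may be computed with $D$ in place of $L_j$. So an operator has the same norm as its full symbol, and no term of a Leibniz product exceeds the product of the norms.

We claim that $\|R_n\|\leq\|L^{-1}\|$ for all $n$. Let $P$ be the operator with symbol $p$, and $\nu>4n$. By Lemma~\ref{poles}, the $B_i=(P^\nu\circ R)_i$, $i\leq n$, are polynomials. The nonzero entries of $B_i$ are principal symbols of entries of $P^\nu L^{-1}-\sum_{i'<i}B_{i'}(t,z,D,\del_x)$. By Lemma~\ref{symbol} and induction, $\|B_i\|\leq\|p\|^\nu\|L^{-1}\|$. Now $B_n-p^\nu R_n$ involves only $R_0,\dots,R_{n-1}$, so the claim follows by induction on $n$.

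Thus $\|(Q\circ R)_n\|\leq\|\del_x\|^{\ord Q}\|L^{-1}\|$. Put $z=t^{b^*}w$ and $\tau=s\xi\theta$. By \eqref{speeds}, $p$ is $\xi^N$ times a power of $t$ times a holomorphic function without zeros for $t^{1/q}$ small, $|w|\leq5\Lambda$, $|\theta|=c$. Integration over this circle shows that $t^{n_1+nb^*}a_n$ is holomorphic in $(t^{1/q},w)$ on that polydisc, where $n_1\geq1+\deg L^{-1}$ is a positive integer. By Lemma~\ref{poles}, $a_n=0$ for $4n<K$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S4}

\subsection{Reduction of the problem}

Let $u$ be the solution of $Lu=0$ with $u(t_0,x)=e^{ix\xi}u_0$, where $\xi\in\R$ and $|u_0|=1$. By the linear Cauchy--Kowalevski theorem, $u$ is holomorphic in a fixed neighborhood of the origin. Moreover, $|u(t,x)|$ is at most a constant times the maximum of the data on the disc of radius $C|t-t_0|$ about $x$. So, for small $r$ and $T$,
\begin{equation}\label{CK}
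|u(t,x)|\leq Ce^{C|t-t_0||\xi|-\xi\Im x},\qquad|x|\leq4r,\quad|t|,|t_0|\leq T .
\end{equation}

\begin{proposition}\label{plane}
Assume that the eigenvalues are real and that \eqref{Levi} holds for $\psi\in\Psi$. For each small $r>0$, there are $T$, $C$, $n_2$ such that
\[
|u(t,x)|\leq C(1+|\xi|)^{n_2},\qquad0\leq t_0\leq t\leq T,\quad-r/4\leq x\leq r/4 .
\]
\end{proposition}

Let us derive the sufficiency in (a), as well as (b) and (c), from this proposition. It applies to $-L^{\mathrm t}$ too. Let $0\leq t_1\leq t_0\leq T$, and let $V_1$ be supported in $[-r/8,r/8]$. Fourier superposition gives a solution of $L^{\mathrm t}V=0$, $V(t_1)=V_1$, with $|V(t_0,x)|\leq C\|V_1\|_{C^n}$ for a fixed $n$. For small $T$, Holmgren's theorem shows that $V$ vanishes near $|x|=r/5$. Hence $\int_{-r/5}^{r/5}u\cdot V\,dx$ does not depend on $t$, and
\[
\Bigl|\int u(t_1,x)\cdot V_1(x)\,dx\Bigr|\leq C\|V_1\|_{C^n}.
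\]
By \eqref{CK}, $u(t_1,\cdot)$ differs on $[-r,r]$ by $O(1)$ from a polynomial $g$ of degree $O(1+|\xi|)$. Take $V_1=(r^2/64-x^2)_+^{n+1}\,\bar g$. Markov's inequality then bounds $g$ on $[-r/8,r/8]$ by a power of $1+|\xi|$.

So $u$ is polynomially bounded for all $t,t_0\in[0,T]$ and, by reflection, for all $t,t_0\in[-T,0]$. By \eqref{CK} and the two-constants theorem, the bound persists for $|\Im x|\leq(1+|\xi|)^{-1}r$ over a smaller interval. Each derivative therefore costs one power of $1+|\xi|$. Fourier superposition and Duhamel's principle now solve \eqref{CP} on either side of $t=0$, in both directions, with a fixed loss. Restarting at $t=0$ with data cut off near the origin, we obtain well-posedness and (c).

\subsection{Proof of Proposition~\ref{plane}}

Let $\xi=1/h$ with $h>0$ small. Negative $\xi$ are treated in the same way, using the lower half-plane. For $t\leq h$, the estimate follows from \eqref{CK}. For $t\geq h$ we work at a small height $y=\Im x>0$, where the roots do not collide. The constant $\Lambda$ is chosen first, then $r$, then $T$. There are three steps.

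\medskip
\textbf{First step (Bands and a priori bounds).}\enspace
Let $\mathcal B$ be the finite set consisting of all finite $b_G$ and the vanishing orders of all nonzero $\Im\chi_\nu$. We divide $[h,T]$, at finitely many fixed powers of $h$, into intervals $I=[t',t'']$. To each we assign a height $y_I$, which is $0$ or $h^a$ with $0<a<1$. We arrange that $t''y_I\leq h$ and that, for some $\vartheta>0$ and each $b\in\mathcal B$,
\begin{equation}\label{dich}
t^b\leq h^{2\vartheta}(y_I+h)\ \text{ on }I\qquad\text{or}\qquad t^b\geq h^{-2\vartheta}(y_I+h)\ \text{ on }I .
\end{equation}
This is possible by compactness of the range $[0,1]$ of $\log t/\log h$. Near $0$, take $y_I=0$. Near $a'>0$, take $a\in(1-a',1)\setminus a'\mathcal B$. We discard the times before $t_0$ and fix one interval $I$.

Choose $C_1$ with $|\lambda_j|\leq C_1$ and $|\Im\lambda_j|\leq C_1|y|$, and let $C_1T\leq r/4$. Put
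\[
\kappa=H\bigl(|\Re x|+C_1t-r/2\bigr)_+^2,\qquad H=C_2t''/h .
\]
By \eqref{CK}, we can fix $C_2$ so that $|u|\leq e^{\kappa-y/h}$ for $|\Re x|\geq3r/4$. For $|y|\leq r$, define
\[
\Gamma(t,y)=\max\Bigl\{1,\ \sup_{|\Re x|\leq2r,\ \Im x=y}|u|\,e^{y/h-\kappa}\Bigr\},\qquad\fM=\Gamma(t,y)\,e^{\kappa-y/h}.
\]
The function $(\log|u|+y/h-\kappa)_++Hy^2$ is subharmonic in $x$ and equals $Hy^2$ for $|\Re x|\geq3r/4$. Hence $\log\Gamma+Hy^2$ is convex in $y$. Since $0\leq\log\Gamma\leq CH$ by \eqref{CK},
\begin{equation}\label{slope}
|\del_y\log\Gamma|\leq CH\leq\frac1{2h}\qquad\text{for }|y|\leq r/2,
\end{equation}
if $T$ is small. Let $\Gamma_0=\Gamma(t',0)$ and $\Gamma_1=\max_I\Gamma(t,0)$. We shall prove that
\begin{equation}\label{goal}
\Gamma_1\leq Ch^{-C}\Gamma_0 .
\end{equation}
This implies the proposition, because $H$ increases from one interval to the next and $\kappa=0$ for $|\Re x|\leq r/4$.

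Let $\omega\geq1$ be a large parameter. The \emph{band} is the set where $t\in I$, $|\Re x|\leq r$, and
\[
1\leq\eta\leq3,\qquad\eta:=\frac{ye^{-C_1(t-t')}-y_I}{\omega h\log(1/h)} .
\]
Its \emph{roof} is the part $\eta=3$. On the band, $y$ lies between $y_*:=y_I+\omega h\log(1/h)$ and $4y_*$. By \eqref{dich}, all its points are regular, so the eigenvalues are single-valued and holomorphic there. Also $d\geq y_*$, whence $h/d\to0$ as $h\to0$. We use the weight
\[
\fw=e^{y_I/h-\kappa}\,h^{-\omega\eta/4}.
\]
Both $\eta$ and $\fw$ are nonincreasing along each complex characteristic $\dot x=\lambda_j(t,x)$, $t$ real. From \eqref{slope} and $t''y_I\leq h$, we get, for small $T$ independent of $\omega$,
\begin{equation}\label{size}
C^{-1}\Gamma(t,0)\,h^{\omega(3\eta/4+1/10)}\leq\fw\fM\leq C\,\Gamma(t,0)\,h^{\omega(3\eta/4-1/10)}.
\end{equation}

Call a function $v$ \emph{controlled} on a set if, for small $h$,
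\[
\fw|v|\leq Ch^{-n}\bigl(\Gamma_0+h^{2\omega}\Gamma_1\bigr)
\]
on this set. The exponent $n$ is required to be independent of $\omega$, and of the number $K$ and the truncations chosen below. The constant $C$ may depend on all of these. By \eqref{size}, $\fM$ is controlled for $t=t'$ and within distance $h$ of the roof. The functions $h^{2\omega}\fM$ and $e^{\kappa-y/h}$ are controlled on the whole band.

Let $\langle v\rangle$ be the supremum of $\fw|v|$ on the vertical segment from the given point up to the roof. Since $\del_y\log\fw\geq1/(8h)$, integration along the segment gives
\begin{equation}\label{vert}
\langle v\rangle\leq8\langle h\del_xv\rangle+(\fw|v|)\big|_{\eta=3}.
\end{equation}

Call the top cluster \emph{active}. The children of an active cluster $G$ are active if $b_G$ satisfies the second alternative in \eqref{dich}. For active $G$, let $\Sigma_G$ be the part of the band where
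\[
|\Re z|\leq2\Lambda t^{b^*},\qquad\eta\geq1+i/N,
\]
$i<N$ being the number of ancestors of $G$. For the top cluster, $\Sigma_G$ is the whole band. Put $\Sigma_G'=\Sigma_G\cap\{|\Re z|\geq\Lambda t^b\}$ if $G$ has active children, and $\Sigma_G'=\Sigma_G$ otherwise. By \eqref{dich}, $\Sigma_G'\subset\Omega_G$ in both cases. We take $\Lambda$ so large that $|\phi_G-\phi_{G^*}|\leq\Lambda t^{b^*}/2$.

Next, we let the formal series of Proposition~\ref{proj} act on $u$. Let $\del_x^{-1}$ be integration from the point $ir/2$. On the line $y=r/2$, we have $u=O(e^{-r/4h})$, which is exponentially smaller than $\fM$ on the band. By \eqref{slope}, $\fM e^{y/2h}$ is nonincreasing in $y$. Hence, on the band,
\[
|(h\del_x)^nu|\leq C_n\fM,\qquad n\in\mathbb Z ;
\]
for $n>0$ this is Cauchy's estimate. Likewise, repeated integration by parts expands $\del_t\del_x^{-n}u=-\del_x^{-n}(A\del_xu+Bu)$ into its formal Leibniz series, with a remainder bounded by any prescribed power of $h$ times $\fM$.

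For an active $G$ other than the top cluster, $h/t^{b^*}\leq h^\vartheta$. So the series in Proposition~\ref{proj}~(b), applied to $u$, gain a factor $h^\vartheta$ with each term. If they are truncated far enough, the identities of Proposition~\ref{proj}~(a) hold on $u$ up to any prescribed power of $h$ times $\fM$, along with any prescribed number of derivatives. Let $u_G$ be such a truncation of $\Pi_Gu$; for the top cluster, $u_G=u$. Given $\omega$, we choose first $K$, then $l$ and $l'$ by Proposition~\ref{pointwise}, and then the truncations, so that on $\Sigma_G$
\begin{equation}\label{uG}
[u_G]\leq Ch^{-n_1}\fM,\qquad h^{-kN}\bigl[(h/s)^{mK}P_G^Ku_G\bigr]+h^{-l'}[Lu_G]\leq Ch^{2\omega}\fM .
\end{equation}
It suffices that $\vartheta K/4\geq2\omega+kN+n_1$. As before, the term with $P_G$ is absent for the top cluster. All truncation errors below are also taken to be $O(h^{2\omega}\fM)$, hence controlled.

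\medskip
\textbf{Second step (Estimate for one cluster).}\enspace
For each active $G$, the function $u_G$ is controlled on $\Sigma_G'$.

\begin{proof}
We argue by induction, starting from the top cluster. Let $E$, $E_i$, $E'$ be formed with $v=u_G$. By \eqref{pa} and \eqref{uG}, all $E_i$ are controlled for $t=t'$ and on the roof.

They are also controlled on the lateral sides of $\Sigma_G$. For the top cluster, this follows from $|u|\leq e^{\kappa-y/h}$ near these sides. Otherwise, the discs of radius $h$ about points of the sides lie in $\Sigma_{G^*}'$, apart from points within distance $h$ of the roof. So $u_{G^*}$ is controlled on these discs. Then $((h\del_x)^n\circ\Pi_{G^*})u$ is controlled on the sides for each $n\in\mathbb Z$, by Cauchy's estimate for $n\geq0$ and by \eqref{vert} for $n<0$. By Proposition~\ref{proj}, $h^{|\alpha|}\nabla^\alpha u_G$ is a combination of these functions with coefficients $O(h^{-n_1})$, up to a truncation error. So $[u_G]$ is controlled there, and \eqref{pa} applies.

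On vertical segments, $\rho$ varies by a bounded factor. Hence \eqref{vert} gives $\langle E_i\rangle\leq C\langle E_{i+1}\rangle+\cdots$ for $i<l$, where the dots stand for a term $Ch^{-n}(\Gamma_0+h^{2\omega}\Gamma_1)$ as in the definition of control. Combine this with \eqref{pb}, \eqref{uG}, and $h/d\leq h/y_*\to0$. We find
\begin{equation}\label{rest}
\langle E'\rangle\leq o(1)\langle E\rangle+\cdots\qquad(h\to0).
\end{equation}

Now consider characteristics $\dot x=\lambda_j$, $j\in G$, in $\Sigma_G'$. By \eqref{speeds},
\begin{equation}\label{slow}
|\dot z|\leq C(\Lambda^{-1}+T)\,|z|/t,
\end{equation}
with $C$ independent of $\Lambda$. For large $\Lambda$ and small $T$, a characteristic followed backward in time therefore cannot leave $\Sigma_G'$ through $|\Re z|=\Lambda t^b$. Nor can it leave through the bottom, since $\eta$ does not increase with $t$. So it ends at $t=t'$, on the roof, or on a lateral side of $\Sigma_G$. At all these places, $E$ is controlled.

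For $\psi\in\Psi\setminus\{\phi\}$, let $\zeta=\psi-\phi$. This is a Puiseux series vanishing at $0$, so $t\zeta'/\zeta$ lies between positive constants. Since $x-\psi=z-\zeta$, estimate \eqref{slow} gives
\[
-\sgn\zeta\;\frac{d}{dt}(\Re x-\psi)\geq\frac{c|z|-C|x-\psi|}{t},\qquad
\Bigl|\frac d{dt}(x-\psi)\Bigr|\leq C\,\frac{|z|+|x-\psi|}t .
\]
The second inequality yields $|\frac d{dt}\log\rho|\leq C/\rho$ almost everywhere. By the first one, the function
\[
\Phi=C_3\log t-\sum_{\psi\in\Psi\setminus\{\phi\}}\sgn(\psi-\phi)\,\arsinh\frac{\Re x-\psi}{y_*},
\]
with $C_3$ large, satisfies
\begin{equation}\label{Phi}
\dot\Phi\geq c/\rho,\qquad|\Phi|\leq C\log(1/h).
\end{equation}
These constants do not depend on $\omega$ or $K$. Note that $\Phi$ does not depend on $y$.

Let $v_\bk=\rho^{|\bk|}(h\del_x)^lL^\bk u_G$ with $\bk<\uk$, and choose $j$ with $k_j<k$. By \eqref{pc} and \eqref{rest}, along the characteristics of $L_j$ and for small $h$,
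\[
\fw|\dot v_\bk|\leq(C_4/\rho+C_K)\langle E\rangle+\cdots,
\]
where $C_4$ is independent of $\omega$ and $K$; we have used that $\rho\geq h^2$. Put
\[
g=\exp(2c^{-1}C_4\Phi+2C_Kt),\qquad E^*=\sup_{\Sigma_G'}\fw E/g .
\]
Then $\langle E\rangle\leq gE^*$, and \eqref{Phi} gives $\fw|\dot v_\bk|\leq\frac12\dot gE^*+\cdots$. Integrate from the point where the characteristic enters $\Sigma_G'$. As $\fw$ is nonincreasing, we get $\fw|v_\bk|\leq\frac12gE^*+\cdots$. By \eqref{Phi}, $g^{\pm1}=O(h^{-n})$ with $n$ independent of $\omega$ and $K$. Hence $E^*\leq\frac12E^*+\cdots$, and $E$ is controlled. In particular, $(h\del_x)^lu_G$ is controlled, and then so is $u_G$, by \eqref{vert}.
\end{proof}

\textbf{Third step (Conclusion).}\enspace
If $G$ has active children $G'$, then on $\eta=2$ the set $\Sigma_G\setminus\Sigma_G'$ lies in every $\Sigma_{G'}$. There $u_G=\sum u_{G'}$ up to a truncation error. By induction from the smallest active clusters upward, $u_G$ is controlled on $\Sigma_G\cap\{\eta=2\}$. Thus $u$ is controlled on $\eta=2$, and by the definition of $\Gamma$, so is $\fM$. By \eqref{size},
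\[
h^{8\omega/5}\,\Gamma_1\leq Ch^{-n}\bigl(\Gamma_0+h^{2\omega}\Gamma_1\bigr),
\]
where $n$ does not depend on $\omega$. Fix $\omega>5n/2$. For small $h$, the last term is absorbed, and \eqref{goal} follows. \qed

\subsection{Necessity}\label{nec}

Assume that \eqref{CP} is well-posed. Apply Holmgren's theorem and the closed graph theorem on a small triangle about the origin with base on a line $t=t_0<0$. This gives the usual estimate
\begin{equation}\label{apriori}
\sup_{t\leq t_1}|U|\leq C\|LU\|_{C^k(\{t\leq t_1\})}
\end{equation}
with a fixed $k$, for all $t_1$ and all smooth $U$ supported near the origin. By the Lax--Mizohata theorem, see \cite{IP,N14}, such an estimate forces the eigenvalues to be real. So Section~\ref{S2} applies. We take $w_0$ real and the eigenvalues ordered, and we have to show that the excess \eqref{excess} vanishes.

\begin{lemma}\label{growth}
Fix a scale and an index $j$. For all but finitely many rational $\gamma>\gamma_j$, the following holds: if $\fe(\gamma,\delta)=0$ for all $\delta>\beta$ close to $\beta$, then $\fe(\gamma,\delta)=0$ for all $\delta>\beta$.
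\end{lemma}

\begin{proof}
\emph{A scalar equation.} Let $\mathcal A$ be the countable algebra generated over $\mathbb Q$ by $t$, $\lambda_j$, the entries of $A$ and $B$, and all their derivatives. Let $\mathbb K$ be the skew field of fractions of $\mathcal A[\del_x]$. The ring $\mathbb K[\del_t]$ is simple, as one sees by taking commutators with $t$, and it is not Artinian. Over such a ring, every module of finite length is cyclic \cite[\S5.7]{MR}. This applies to $\mathbb K[\del_t]^N/\mathbb K[\del_t]^NL$, which has dimension $N$ over $\mathbb K$. Hence $L$ is conjugate, by a matrix in $GL_N(\mathbb K)$, to the companion system of a scalar operator $P_0^{-1}P_1$, where $P_0\in\mathcal A[\del_x]$ and $P_1\in\mathcal A[\del_t,\del_x]$. In particular,
\[
\fe=\deg P_1-\deg P_0-\deg p .
\]

\emph{An unstable root.} Consider the finitely many rational lines in the $(\gamma,\delta)$-plane on which two terms of $P_1$, of $P_0$, or of $p$ have equal degree. Exclude the values of $\gamma$ at their intersection points and on lines $\gamma=\mathrm{const}$. Suppose that $\fe(\gamma,\cdot)$ vanishes up to some $\delta>\beta$ and then becomes positive. Exactly one of the lines passes through $(\gamma,\delta)$. Since $\fe\geq0$, we have near this point
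\[
\fe(\gamma',\delta')=\bigl(a(\delta'-\delta)-a'(\gamma'-\gamma)\bigr)_+,\qquad a>0 .
\]
Along rays, $\fe$ is convex and eventually zero, so it decreases strictly where it is positive. Thus $a'>a$, and the line has slope $d\gamma/d\delta=\theta:=a/a'\in(0,1)$. Neither $\deg p$ nor $\deg P_0$ breaks along such a line. So $\deg P_1$ does.

For an operator $Q$, let $Q^0(w,\tau,\xi)$ be obtained from its terms of top degree by writing $\tau$, $\xi$ for $L_j$, $\del_x$ and keeping the leading coefficient in $t$. Then $P_1^0$ has at least two terms $\tau^i\xi^k$, and $i\theta+k$ is the same for all its terms. Choose real $w_0$ and $\xi\neq0$ so that the nonzero coefficients of $P_1^0$ do not vanish at $w_0$, and so that $Q^0(w_0,\pm i\xi)\neq0$ for all nonzero $Q\in\mathcal A[\del_x]$. This is possible by countability. There is a root $\tau_0\neq0$ of $P_1^0(w_0,\cdot,i\xi)$. By quasi-homogeneity, $e^{i\pi n\theta}\tau_0$ is a root of $P_1^0(w_0,\cdot,(-1)^ni\xi)$ for every $n\in\mathbb Z$. As $0<\theta<1$, one of these roots has positive real part. Changing the sign of $\xi$ if necessary, we get
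\[
P_1^0(w_0,\tau,i\xi)=0,\qquad\Re\tau>0 .
\]

\emph{An asymptotic solution.} Let $x_h(t)$ be the characteristic of $L_j$ through the point $t=h$, $w=w_0$. Fix a rational $\vartheta$ with $0<\vartheta<\min\{1,\delta-\beta\}$, and put
\[
t=h+h^\gamma t',\qquad x=x_h(t)+h^\delta x',\qquad x''=h^\vartheta x' .
\]
Along $x_h$, the derivative $dw/dt$ is $t^{-\gamma_j}$ times a holomorphic function of $(t^{1/q},w)$. Hence $t/h$ and $w$ are holomorphic functions of $h^{1/q}$, $h^{\gamma-\gamma_j}t'$, and $h^{\delta-\beta-\vartheta}x''$. Moreover, $h^\delta\del_x=\del_{x'}$, and $\val\del_x\lambda_j\geq0$ gives
\[
h^\gamma L_j=\del_{t'}+O(h^{\gamma-\vartheta}x'')\,\del_{x'} .
\]
After increasing $q$, let $\mathcal S$ be the space of formal Laurent series
\[
e^{\tau t'+i\xi x'}\sum_nh^{n/q}v_n(t',x''),
\]
where the $v_n$ are polynomials in $t'$ with coefficients in $C_0^\infty(-1,1)$. Each $Q\in\mathcal A[\del_t,\del_x]$ acts on the amplitudes as $h^{-\deg Q}Q^0(w_0,\tau+\del_{t'},i\xi)$ plus higher powers of $h$. The nonzero elements of $\mathcal A[\del_x]$ act bijectively, so $\mathcal S$ is a $\mathbb K[\del_t]$-module.

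The operator $P_1^0(w_0,\tau+\del_{t'},i\xi)$ is nonzero and has constant coefficients. It is therefore surjective on polynomials, and it annihilates constants. Solving recursively, we find a nonzero $v\in\mathcal S$ with $P_1v=0$. This yields a nonzero $U\in\mathcal S^N$ with $LU=0$, which we normalize to begin with the power $h^0$.

Truncate $U$ at the power $h^n$. Multiply it by a cut-off in $t'$ that equals $1$ on $[-n\log(1/h),0]$ and is supported within distance $1$ of this interval. The support of the resulting function shrinks to the origin as $h\to0$. For $t_1=h$, the left-hand side of \eqref{apriori} is bounded away from zero. Since $\Re\tau>0$, the right-hand side is $O(h^{cn-C})$, with $c>0$ and $C$ independent of $n$. For large $n$, this is a contradiction.
\end{proof}

It remains to verify the hypothesis of the lemma. Fix $\psi$, $\beta$, $j$, and choose rational numbers $0=\beta_0<\beta_1<\dots<\beta_n=\beta$ with steps at most $1/2$. Let $\fe_\nu$ be the excess at the scale $(\psi,\beta_\nu)$, $\nu\geq1$. At this scale, Lipschitz continuity gives
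\begin{equation}\label{freeze}
\val\bigl(\lambda_i(t,x)-\lambda_i(t,\psi(t))\bigr)\geq\beta_\nu\qquad\text{for all }i .
\end{equation}
In particular, the threshold $\gamma_j$ is nondecreasing in $\nu$. Take a rational $\gamma$ above the threshold for $\beta$, and not exceptional for any of these scales. We show by induction that $\fe_\nu(\gamma,\delta)=0$ for all $\delta>\beta_\nu$.

For $\nu=1$ and $\beta_1<\delta\leq1$, the matrix $L-L_j\mathbf 1$ has degree less than $\gamma$. So $\deg\Det L=N\gamma=\deg p$, and Lemma~\ref{growth} applies.

Now let $\beta_{\nu+1}<\delta\leq\beta_\nu+1$. By \eqref{freeze}, $\deg p$ is the same at the two scales. At both of them, degrees can be computed with $X=\del_t+\lambda_j(t,\psi(t))\del_x$. The minors defining $V_n(L)$ then belong to $\C\{t^{1/q},x-\psi\}[1/t]$, so their valuations do not decrease when the exponent of the scale increases. By Lemma~\ref{volume},
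\[
0\leq\fe_{\nu+1}(\gamma,\delta)\leq\fe_\nu(\gamma,\delta)=0,
\]
and Lemma~\ref{growth} applies again.

By continuity, \eqref{Levi} holds for all weights. For $t<0$, the same proof works at the times $t=-h$; one only has to choose the root $e^{i\pi n\theta}\tau_0$ in the half-plane that produces growth for increasing $t$. Theorem~\ref{main} is proved. \qed

\section{Applications}\label{S5}

\subsection{Strongly hyperbolic systems}

\begin{proof}[Proof of Theorem~\ref{strong}]
Obviously (a) implies (b). We have
\[
\deg\Det(L+E_{ab})=\deg\Det L+\deg\bigl(1+(L^{-1})_{ba}\bigr).
\]
If (b) holds, both determinants have the degree of $p$, by Theorem~\ref{main}. Hence $\deg(L^{-1})_{ba}\leq0$, and (c) follows.

Assume (c). The entries of $L^{-1}$ have order at most $-1$. By Lemma~\ref{symbol} and \eqref{asympt}, their degrees decrease strictly along rays. So they are negative whenever the inequalities \eqref{weights} are strict. Since $\deg B'\leq0$, we get $\deg\Det(\mathbf 1+L^{-1}B')=0$. Thus $L+B'$ satisfies \eqref{Levi} for these weights, and for all weights by continuity. Theorem~\ref{main} gives (a).
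\end{proof}

\subsection{Cyclic systems}

Consider the system
\begin{equation}\label{cyclic}
\begin{aligned}
(\del_t+\lambda_i\del_x)U_i+a_i\,\del_xU_{i+1}&=F_i,\qquad1\leq i<N,\\
(\del_t+\lambda_N\del_x)U_N+a_NU_1&=F_N,
\end{aligned}
\end{equation}
where the $a_i(t,x)$ and $\lambda_i(t,x)$ are analytic, and the $\lambda_i$ are real.

\begin{proposition}
The Cauchy problem for \eqref{cyclic} is well-posed if and only if, for both signs of $t$, all scales, and all $j$,
\begin{equation}\label{cyc}
\val(a_1\cdots a_N)\geq\sum_{i\neq j}\val(\lambda_i-\lambda_j)-\gamma_j .
\end{equation}
\end{proposition}

\begin{proof}
For $a_N=0$, the system is triangular and satisfies \eqref{Levi}. The term with $a_N$ multiplies the determinant by
\[
1\pm L_1^{-1}a_1\del_xL_2^{-1}\cdots a_{N-1}\del_xL_N^{-1}a_N .
\]
Since $\fe\geq0$, condition \eqref{Levi} amounts to
\[
(N-1)\delta-\val(a_1\cdots a_N)\leq\gamma+\sum_{i\neq j}\max\{\gamma,\ \delta-\val(\lambda_i-\lambda_j)\}.
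\]
This follows from \eqref{cyc}. Conversely, it gives \eqref{cyc} for $\gamma=\gamma_j$ and $\delta\to\infty$.
\end{proof}

\begin{example}
(a) Let $\lambda_j=jt^l$ and $a_1\cdots a_N=t^k$. Then \eqref{cyclic} is well-posed exactly if $k\geq(N-1)l-1$. For $N=2$, this is the condition from which we started.

(b) Let $\lambda_j=j(x-t^l)$ with $l\geq1$, and $a_1\cdots a_N=t^k(x-t^l)^n$. At any scale, put $\beta'=\val(x-t^l)$. Then $\gamma_j\geq\max\{1,\beta'-l+1\}$, with equality at the scale $(t^l,\beta')$. So \eqref{cyc} reads
\[
k+n\beta'\geq(N-1)\beta'-\max\{1,\beta'-l+1\}\qquad\text{for all }\beta'>0 .
\]
The problem is therefore well-posed exactly if $n\geq N-1$, or $n=N-2$ and $k\geq l-1$.
\end{example}

\appendix
\section{Appendices}

\subsection{Proof of Lemma~\ref{roots}}\label{A1}

(a) Let $t$, $x_0$ be real, and let $\theta\in\C$ have a small distance $\varrho>0$ from the spectrum of $A(t,x_0)$. By Lipschitz continuity, the function
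\[
g(x)=\frac{\det(\theta-A(t,x))}{\det(\theta-A(t,x_0))}
\]
is uniformly bounded for real $x$ with $|x-x_0|\leq\varrho$. The denominator has modulus at least $\varrho^N$. So $g$ differs by $O(1)$ from its Taylor polynomial of degree $N-1$ on the complex disc $|x-x_0|\leq\varrho$. Hence $g$ is bounded on this disc, and since $g(x_0)=1$, it has no zeros for $|x-x_0|\leq\varrho/C$. Thus each eigenvalue at $x$ lies within $C|x-x_0|$ of an eigenvalue at $x_0$. Continuity along the segment from $x_0=\Re x$ to $x$ gives the numbering.

At a regular point, each eigenvalue is holomorphic on the disc of radius $d/4$ about $x$. Since $|\Im x|\leq d$, its values there form a connected subset of a union of $N$ discs of radius $Cd$. Its oscillation is therefore $O(d)$, and Cauchy's estimates apply.

(b) The Picard iterates $\phi^{(0)}=0$, $\phi^{(n+1)}(t)=\int_0^t\lambda_j(t',\phi^{(n)}(t'))\,dt'$ are convergent Puiseux series, and $\phi_j-\phi^{(n)}=O(t^{n+1})$.

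Suppose that $\phi_j-\chi_\nu=O(t^\infty)$ for some $\nu$. Then $\chi_\nu$ is real, and the Puiseux series $\chi_\nu-\int_0^t\lambda_j(t',\chi_\nu)\,dt'$ is $O(t^\infty)$, hence zero. So $\phi_j=\chi_\nu$.

Otherwise, for large $n$ all $\chi_\nu-\phi^{(n)}$ vanish to order less than $n$. With $x=\phi^{(n)}(t)+t^nw$, the root $\lambda_j$ is then holomorphic in $(t^{1/q},w)$ near $(0,0)$. So is $\del_x\lambda_j$, because it is bounded at real points. The further iterates therefore converge uniformly on a complex disc in the variable $t^{1/q}$. \qed

\subsection{Proof of Lemma~\ref{volume}}\label{A2}

Extend the degree to exterior powers of the space of row vectors, formed over the coefficient field. This is done as in \eqref{deg}, an exterior product of basis monomials being given the sum of their degrees. By Gaussian elimination with pivots of maximal degree,
\[
\deg(v_1\wedge\dots\wedge v_i\wedge v)=\deg(v_1\wedge\dots\wedge v_i)+\min_{v'\in\cV}\deg(v-v'),
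\]
where $\cV$ is the span of the independent vectors $v_1,\dots,v_i$. Put
\[
V(M,\cV)=\deg(v_1M\wedge\dots\wedge v_iM)-\deg(v_1\wedge\dots\wedge v_i).
\]
Then $V_n(M)=V(M,\cV_n)$, where $\cV_n$ is the space of vectors of order at most $n$.

Since $M$ is invertible over the skew field, $|\deg vM-\deg v|\leq C_M$ for all $v\neq0$. By the first formula, $V(M,\cV)$ changes by at most $C_M$ when the dimension of $\cV$ is raised by one. For a suitable $i$, both $\cV_n$ and $\cV_nM$ have codimension $O(n)$ in $\cV_{n+i}$. Therefore
\begin{equation}\label{additive}
V_n(MM')=V_n(M)+V(M',\cV_nM)=V_n(M)+V_n(M')+O(n).
\end{equation}

If $M$ is diagonal, additivity of the degree gives $V_n(M)=\binom{n+2}2\deg\Det M$. An elementary matrix $M=\mathbf 1+QE_{ab}$, $a\neq b$, is conjugate to its square by a constant diagonal matrix, so $V_n(M)=O(n)$ by \eqref{additive}. The lemma thus holds for these two kinds of matrices. Any two nonzero elements of $\cD$ have a common nonzero left multiple. Hence a general $M$ becomes diagonal after multiplication on the left by finitely many such matrices over $\cD$. The lemma now follows from \eqref{additive} and the multiplicativity of $\Det$. \qed

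\end{document}
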